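# Hearing the shortest billiard trajectory of a convex drum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask whether the Dirichlet spectrum of a smooth strictly convex domain reveals the length $\ell$ of its shortest periodic billiard trajectory. The shortest trajectories may be degenerate and infinite in number, and they may have different numbers of reflections. Two results are obtained:

(i) in the plane, $\ell$ is always the first positive singularity of the wave trace, so one can hear $\ell$, and one can hear whether the domain has constant width;

(ii) in three dimensions there is a domain whose wave trace is $C^\infty$ near $\ell$.

Both follow from one formula, valid in every dimension. After the frequency is replaced by a large real Laplace parameter, the shortest trajectories with $m$ reflections contribute $(-i)^m$ times a positive quantity, up to a common factor.

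AMS: 58J50, 35R30, 37C83, 52A20

## 1. Introduction

This paper studies the first positive singularity of the wave trace of a convex domain, without any genericity assumption.

We begin with the setting. Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded convex domain with $C^\infty$ boundary and outward unit normal $\nu$. Throughout, $\Omega$ is *strictly convex*, meaning that the second fundamental form $II$ of $\partial\Omega$ is positive definite. Let $\lambda_1^2\le\lambda_2^2\le\cdots$ be the Dirichlet eigenvalues. The wave trace is the distribution
$$w(t)=\sum_j\cos(\lambda_jt).$$

For $x=(x_1,\dots,x_m)$, with indices taken modulo $m$, put
$$L(x)=\sum_j|x_{j+1}-x_j|,\qquad u_j=\frac{x_{j+1}-x_j}{|x_{j+1}-x_j|}.$$
A *periodic trajectory with $m\ge2$ reflections* is a critical point of $L$ on $(\partial\Omega)^m$ with $x_j\ne x_{j+1}$ for all $j$. Equivalently,
$$u_{j-1}-u_j=\alpha_j\nu(x_j),\qquad \alpha_j=2\cos\theta_j>0,\tag{1.1}$$
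where $\theta_j$ is the angle of incidence. We write $\ell=\ell(\Omega)$ for the least length of a periodic trajectory.

The Poisson relation of Andersson and Melrose [1] says that each positive singularity of $w$ is the length of a periodic trajectory or of a closed geodesic of $\partial\Omega$. For inverse problems one needs the converse.

**Problem 1.** Which lengths of periodic trajectories are singularities of $w$?

We treat its first instance.

**Problem 2.** Is $\ell(\Omega)$ always a singularity of $w$?

The formula of Guillemin and Melrose [7] gives the singularity produced by a nondegenerate trajectory, and for generic domains every length is singular [14]. Two difficulties remain for a given domain. Degenerate trajectories need not produce an asymptotic expansion, and trajectories of equal length may cancel.

Soga [15] proved that certain oscillatory integrals with degenerate phase and positive amplitude are not rapidly decreasing. Results of this type were applied by Marvizi and Melrose [13] to planar trajectories near the boundary, under a non-coincidence condition on lengths. Hezari and Zelditch [9] applied them to nearly circular domains. In the other direction, Koval and Vig [12] constructed planar domains in which trajectories with different Maslov indices cancel to any prescribed finite order. I know of no earlier answer to Problem 2 for general strictly convex domains.

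We test for a singularity with the following function.

**Definition 1.1.** For real $\chi\in C_0^\infty(0,\infty)$, the *indicator function* is
$$I(\lambda;\chi)=2\int e^{i\lambda t}\chi(t)w'(t)\,dt,\qquad\lambda>0.$$

Since $w$ is real, $\chi w'$ is smooth if and only if $I(\lambda;\chi)=O(\lambda^{-\infty})$.

In the plane, Problem 2 has an affirmative answer.

**Theorem 1.1.** *For every smooth strictly convex $\Omega\subset\mathbb R^2$,*
$$\min\big(\operatorname{sing\,supp}w\cap(0,\infty)\big)=\ell(\Omega).\tag{1.2}$$
*In particular, two isospectral domains of this class have the same $\ell$.*

By [2], $\ell(\Omega)$ is the Ekeland–Hofer–Zehnder capacity of the unit disc cotangent bundle of $\Omega$. This symplectic capacity is therefore a spectral invariant in the same class.

**Corollary 1.1.** *If two smooth strictly convex planar domains are isospectral and one has constant width, then the other has the same constant width.*

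Indeed, the minimal width $b$ is attained by a chord normal to the boundary at both ends. Cauchy's formula then gives $\ell\le2b\le2|\partial\Omega|/\pi$, with equality in the second step exactly for constant width. Bezdek and Connelly [5] proved that a closed planar convex set of constant width $b$ contains a translate of every closed curve of length at most $2b$. A periodic trajectory has no translate in the open set $\Omega$ (Section 2.1), so constant width implies $\ell=2b$. Thus constant width is equivalent to $\pi\ell=2|\partial\Omega|$, and the perimeter is a heat invariant.

Theorem 1.1 is a case of a criterion valid in all dimensions. Let $J\subset\mathbb Z/4\mathbb Z$ be the set of residues of the numbers of reflections of the shortest trajectories.

**Theorem 1.2.** *Let $n\ge2$. If there is $j\in J$ with $j+2\notin J$, then (1.2) holds.*

Ghomi [6] proved that in a centrally symmetric convex body $\ell$ is four times the inradius, and that all shortest trajectories have two reflections. This yields the following.

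**Corollary 1.2.** *In every dimension, isospectral smooth strictly convex centrally symmetric domains have the same inradius.*

For $n=3$, the hypothesis of Theorem 1.2 fails only if shortest trajectories with two and with four reflections both occur, and none with three. In that situation complete cancellation is possible.

**Theorem 1.3.** *There are a smooth strictly convex $\Omega\subset\mathbb R^3$ and $\delta>0$ such that $w$ is $C^\infty$ on $(0,\ell(\Omega)+\delta)$.*

**Remark 1.1.** Theorem 1.3 shows that the Poisson relation can be a strict inclusion for a convex body, already at the first length. It does not produce isospectral bodies with different $\ell$. Problem 1 for the longer lengths of a planar domain is not settled here.

Theorems 1.1 and 1.2 are proved in Section 2. The key point is Lemma 2.2: near a shortest trajectory, $L$ has a nondegenerate maximum in exactly $n+1-m$ variables, and once these are eliminated it has a minimum. Section 3 proves Theorem 1.3 by rounding a truncated tetrahedron. The Appendix derives the oscillatory integral representation of the indicator function.

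## 2. Proof of Theorems 1.1 and 1.2

### 2.1. Some lemmas on the shortest trajectories

Call a compact set, or a tuple of points, *tight* if none of its translates lies in the open set $\Omega$.

Suppose that $x_j\in\partial\Omega$ and $\sum\beta_j\nu(x_j)=0$, where the $\beta_j\ge0$ are not all zero. Then
$$\sum_j\beta_j(y_j-x_j)\cdot\nu(x_j)\ge0\quad\Longrightarrow\quad y\text{ is tight},\tag{2.1}$$
because $y_j+e\in\Omega$ implies $(y_j+e-x_j)\cdot\nu(x_j)<0$. Summing (1.1) shows that periodic trajectories are tight. So are closed geodesics $\gamma$ of $\partial\Omega$, since $\int II(\dot\gamma,\dot\gamma)\,\nu\,ds=-\int\ddot\gamma\,ds=0$.

The next variational principle is due to D. Bezdek and K. Bezdek [4]. We include a proof.

**Lemma 2.1.** *The length $\ell$ is attained. Every tight closed rectifiable curve has length at least $\ell$, and in the case of equality it is a polygon with at most $n+1$ vertices.*

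*Proof.* Tightness is a closed, translation invariant condition. Hence $L$ has a minimum $\ell_*>0$ on the tight $(n+1)$-tuples.

Suppose that every $n+1$ points of a compact set can be translated into $\Omega$. By compactness they can be translated into one fixed compact convex subset of $\Omega$, and by Helly's theorem so can the whole set. A tight closed curve therefore has a tight inscribed polygon with at most $n+1$ vertices. The curve has length at least $\ell_*$, with equality only if it is that polygon.

It remains to find a periodic trajectory of length $\ell_*$. Let $x$ be a minimizer. Since $sx$ is not tight for $0<s<1$, we may translate $x$ into $\overline\Omega$. The normals at its boundary vertices satisfy a nontrivial relation with coefficients $\beta_j\ge0$. Otherwise some vector would have negative scalar product with all of them, and a small translation would move $x$ into $\Omega$.

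Keep only the vertices with $\beta_j>0$ and delete repetitions. The new tuple is tight and no longer than $x$. By (2.1) it minimizes $L$ on a half-space, so $\partial L/\partial x_j$ is a multiple of $\nu(x_j)$. It is thus a periodic trajectory. $\Box$

Let $\Sigma_m\subset(\partial\Omega)^m$ be the set of shortest trajectories with $m$ reflections. It is empty unless $2\le m\le n+1$. It is compact, as shown in the Appendix. Sums over $m$ below run over the nonempty $\Sigma_m$.

Let $\Pi(y)$ be the unit vector in the direction of $(y_2-y_1,\dots,y_m-y_1)$. It lies in a sphere of dimension $d_m=(m-1)n-1$. The fibres of $\Pi$ are the orbits of the homotheties $y_j\mapsto sy_j+e$, $s>0$.

**Lemma 2.2.** *There is a neighbourhood $U_m$ of $\Sigma_m$ in $(\partial\Omega)^m$ with the following properties.*

(i) *The restriction of $\Pi$ to $U_m$ is a submersion, with fibres of dimension $\mu=n+1-m$.*

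(ii) *The critical points of $L$ along the fibres form a $d_m$-dimensional submanifold $M_m\supset\Sigma_m$, on which the fibre Hessian is negative definite.*

(iii) *On $M_m$ we have $L\ge\ell$, with equality exactly on $\Sigma_m$.*

*Proof.* Fix $x\in\Sigma_m$ and write $\nu_j=\nu(x_j)$. By (1.1),
$$\sum\alpha_j\nu_j=0,\qquad\sum\alpha_j\,x_j\cdot\nu_j=\ell.\tag{2.2}$$

Every linear relation among the $\nu_j$ is a multiple of $\alpha$. Otherwise, combining it with $\alpha$ gives a nontrivial nonnegative relation with a zero coefficient. By (2.1) we could then omit a vertex and retain tightness. As $u_{j-1}\ne u_j$, this strictly shortens the polygon, contrary to Lemma 2.1.

Together with (2.2), this shows that the map
$$(\dot s,\dot e)\longmapsto\big((\dot sx_j+\dot e)\cdot\nu_j\big)_{j}\in\mathbb R^m\tag{2.3}$$
is surjective. Thus the homothety orbit is transversal to $(\partial\Omega)^m$, which proves (i).

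Let $x_j(t)=s(t)x_j+e(t)$ be a curve in the fibre, with $s(0)=1$ and $e(0)=0$. Along it $L=s(t)\ell$. At $t=0$ we have $\dot x_j\cdot\nu_j=0$ and $\ddot x_j\cdot\nu_j=-II(\dot x_j,\dot x_j)$. Multiplying by $\alpha_j$ and summing gives
$$\dot s=0,\qquad \ell\,\ddot s=-\sum_j\alpha_j\,II_{x_j}(\dot e,\dot e).$$
The last expression is negative for $\dot e\neq0$. The implicit function theorem now gives (ii), with $M_m$ transversal to the fibres. If $\mu=0$, then $M_m=U_m$.

At $y\in M_m$ the scale $s$ is critical under the constraints $sy_j+e\in\partial\Omega$. Hence there are Lagrange multipliers with
$$\sum\beta_j\nu(y_j)=0,\qquad\sum\beta_j\,y_j\cdot\nu(y_j)=1.$$
By the surjectivity of (2.3) they are unique and continuous in $y$. On $\Sigma_m$ they equal $\alpha_j/\ell$, so they are positive if $U_m$ is small. Then $y$ is tight and $L(y)\ge\ell$.

If $L(y)=\ell$, then $L$ is critical at $y$ both along $M_m$ and along the fibre. Hence $y\in\Sigma_m$. $\Box$

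### 2.2. The indicator function

Put $\tau=-i\lambda$ and use principal powers of $\tau$. Fix $x_*\in\Omega$ and set $\rho(x)=(x-x_*)\cdot\nu(x)$, which is positive on $\partial\Omega$.

**Proposition 2.1.** *The wave trace is smooth on $(0,\ell)$. Given neighbourhoods $U_m$ of the sets $\Sigma_m$, there is $\delta>0$ such that, for $\chi\in C_0^\infty(\ell-\delta,\ell+\delta)$ equal to $1$ near $\ell$,*
$$I(\lambda;\chi)=\sum_m(-1)^m\tau^{1+m(n-1)/2}\int_{U_m}e^{-\tau L(x)}a_m(x,\tau)\,dS+O(\lambda^{-\infty}).\tag{2.4}$$
*Here $a_m\sim\sum_{k\ge0}a_{m,k}(x)\tau^{-k}$ is supported in a fixed compact subset of $U_m$. Near $\Sigma_m$ the $a_{m,k}$ are real and independent of $\chi$. There, in graph coordinates, $a_{m,k}$ is a smooth function of the $(k+1)$-jets of $\partial\Omega$ at $x_1,\dots,x_m$. On $\Sigma_m$,*
$$a_{m,0}=2\rho(x_1)\cos\theta_1\prod_{j=1}^m\frac{\cos\theta_j}{(2\pi|x_{j+1}-x_j|)^{(n-1)/2}}>0.\tag{2.5}$$

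This is a multiple reflection expansion of the kind introduced by Balian and Bloch [3] and developed by Zelditch [16]. Its proof, which needs no nondegeneracy, is in the Appendix.

We record stationary phase [10, Theorems 7.7.5 and 7.7.6] in terms of $\tau$. For a nondegenerate critical point of index $\mu$ in $q$ variables, possibly depending on parameters,
$$\int e^{-\tau L}a\,dv\sim(-i)^\mu\Big(\frac{2\pi}{\tau}\Big)^{q/2}e^{-\tau L}\sum_{k\ge0}\tau^{-k}D_ka,\tag{2.6}$$
where the right side is evaluated at the critical point. The $D_k$ are differential operators of order $2k$ with real coefficients, and $D_0=|\det L''|^{-1/2}$. The factor $(-i)^\mu$ arises because $e^{i\pi/4}\lambda^{-1/2}=\tau^{-1/2}$, whereas $e^{-i\pi/4}\lambda^{-1/2}=-i\tau^{-1/2}$.

Take $U_m$ from Lemma 2.2. Using a real partition of unity, apply (2.6) along the fibres of $\Pi$. Note that $(-1)^m(-i)^{n+1-m}=(-i)^{n+1}(-i)^m$. With $p=1+\max_m d_m/2$, we obtain for every $N$
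$$I(\lambda;\chi)=(-i)^{n+1}e^{i\lambda\ell}F_N(-i\lambda)+O(\lambda^{p-N}),\tag{2.7}$$
where
$$F_N(\tau)=\sum_m(-i)^m\,\tau^{1+d_m/2}\int_{M_m}e^{-\tau(L-\ell)}\sum_{k<N}b_{m,k}\,\tau^{-k}\,dS.\tag{2.8}$$
The functions $b_{m,k}\in C_0^\infty(M_m)$ are real near $\Sigma_m$, and $b_{m,0}>0$ on $\Sigma_m$.

### 2.3. Passing to a real parameter

Suppose that $w$ is smooth near $\ell$. Choose $\chi$ with sufficiently small support, and fix $N>2p$. Then (2.7) gives $F_N(-i\lambda)=O(\lambda^{p-N})$.

Since $L\ge\ell$ on $M_m$, formula (2.8) defines a holomorphic function that is $O(|\tau|^p)$ on the region $\operatorname{Re}\tau\ge0$, $|\tau|\ge1$. Consider
$$H(\tau)=F_N(\tau)\exp\Big(\big(\tfrac N2-p\big)\log\tau+\tfrac{iN}{2\pi}(\log\tau)^2\Big).$$
On the ray $\arg\tau=\vartheta$ the exponential factor has modulus $|\tau|^{N/2-p-N\vartheta/\pi}$. Thus $H$ is bounded on the boundary of the region and grows at most polynomially inside. By the Phragmén–Lindelöf theorem it is bounded. Hence
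$$F_N(\tau)=O(\tau^{p-N/2})\longrightarrow0\qquad(\tau\to+\infty).\tag{2.9}$$

We now bound $F_N$ from below for real $\tau$. Choose a neighbourhood $V_m$ of $\Sigma_m$ in $M_m$ on which $b_{m,0}\ge c>0$ and the $b_{m,k}$ with $k<N$ are real. By Lemma 2.2(iii), the integral over $M_m\setminus V_m$ is exponentially small.

On $V_m$ the amplitude is at least $c/2$ for large $\tau$. Moreover, $\tau(L-\ell)$ is bounded on the ball of radius $\tau^{-1/2}$ about a point of $\Sigma_m$, because $L|_{M_m}$ has a minimum there. Therefore
$$F_N(\tau)=\sum_m(-i)^mR_m(\tau)+o(1),\qquad R_m(\tau)\text{ real},\quad R_m(\tau)\ge c'\tau,$$
with $c'>0$. If $j\in J$ and $j+2\notin J$, it follows that
$$\operatorname{Re}\big(i^jF_N(\tau)\big)=\sum_{m\equiv j\ (\mathrm{mod}\ 4)}R_m(\tau)+o(1)\longrightarrow\infty.$$
This contradicts (2.9) and proves Theorem 1.2.

For $n=2$ we have $\emptyset\ne J\subset\{2,3\}$, so Theorem 1.1 follows. $\Box$

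## 3. Proof of Theorem 1.3

As in [12], we oppose trajectories of equal length and then adjust the jets of the boundary. Here we must also ensure that these trajectories are the shortest ones.

### 3.1. A truncated tetrahedron

Write $x=(y,z)\in\mathbb R^2\times\mathbb R$. Let $T=\{l_0<0,\dots,l_3<0\}$ be a regular tetrahedron of height $1$, whose base lies in $z=0$ and is centred at the origin. The $l_i$ are affine functions with unit gradients $\nu_i$, and
$$l_0=-z,\qquad\sum l_i=-1,\qquad\nu_i\cdot\nu_k=-\tfrac13\quad(i\ne k).$$
Put $h_0=\sqrt{3/5}$ and $P=T\cap\{z<h_0\}$.

**Lemma 3.1.** *A closed polygon $\gamma\subset\overline P$ that is tight for $P$ and has length at most $2h_0$ is either a doubled vertical segment of length $h_0$ or one of finitely many quadrilaterals of length $2h_0$. Each such quadrilateral has one vertex in the interior of each face of $T$, at height at most $2/5$. It is a nondegenerate minimum of $L$ on the product of the four face planes.*

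These quadrilaterals are the classical periodic trajectories of the regular tetrahedron.

*Proof.* The nonnegative relations among the five normals $\nu_0,\dots,\nu_3,-\nu_0$ are generated by $(1,1,1,1,0)$ and $(1,0,0,0,1)$. By the theorem of the alternative for strict linear inequalities, either $\gamma$ has vertical extent at least $h_0$, or $\sum_i\max_\gamma l_i\ge0$. The first case gives the segment.

In the second case, choose a maximum point of each $l_i$. Relabel these points and the faces by $1,\dots,4$, in their order along $\gamma$. Then $\sum x_j\cdot\nu_j\ge1$.

Set $p_j=\nu_1+\dots+\nu_j-c$, with $c$ chosen so that $\sum p_j=0$. We have $p_4=-(3\nu_1+2\nu_2+\nu_3)/4$, and cyclic symmetry gives $|p_j|^2=5/12$ for all $j$. Hence
$$1\le\sum_j(x_j-x_{j+1})\cdot p_j\le\sqrt{5/12}\;L(x)\le\sqrt{5/12}\cdot2h_0=1.$$
So $\gamma$ is the polygon $x$, and $x_j-x_{j+1}=t_jp_j$ with $t_j\ge0$. The $p_j$ span $\mathbb R^3$, so all $t_j$ are equal, and their value is $3/5$. Since $\gamma\subset\overline T$, each $x_j$ lies on face $j$.

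For each cyclic order of the faces these conditions define exactly one quadrilateral, and it satisfies (1.1). From $p_j\cdot\nu_j=\frac12=-p_{j-1}\cdot\nu_j$ we find that the distances of each vertex from the four faces are $0,\frac3{10},\frac4{10},\frac3{10}$.

Finally, $L$ is convex on the product of the planes. A null vector $\dot x$ of its Hessian satisfies $\dot x_j-\dot x_{j+1}\in\mathbb Rp_j$. As above, this forces $\dot x_j=\dot sx_j+\dot e$. Tangency to the four planes then gives $\dot s=0$ and $\dot e=0$. $\Box$

### 3.2. Rounding the polytope

Let $\epsilon>0$ be small. Call $g\in C^\infty(\mathbb R^2)$ *admissible* if its Hessian is positive definite, $g(0)=0$, $\nabla g(0)=0$ and $|\nabla g|\le2\epsilon$. For $h$ near $h_0$ put
$$f_i=l_i+\epsilon|x|^2\quad(0\le i\le3),\qquad f_4=z-h+g(y),\qquad\Omega=\{\mathcal M_\epsilon(f_0,\dots,f_4)<0\}.$$
Here $\mathcal M_\epsilon$ is the maximum function, mollified in each variable by an even nonnegative kernel supported in $[-\epsilon,\epsilon]$. It is smooth, convex and nondecreasing, and lies between $\max$ and $\max+\epsilon$. It equals the largest argument when that argument exceeds all the others by $2\epsilon$.

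The Hessian of the defining function is at least $\sum_i\partial_i\mathcal M_\epsilon\,f_i''$. This is positive definite if $\partial_i\mathcal M_\epsilon>0$ for some $i\le3$. Otherwise the tangent plane is not vertical, and $f_4''$ is positive definite on it. So $\Omega$ is smooth and strictly convex.

As $\epsilon\to0$ and $h\to h_0$, the domain $\Omega$ converges to $P$, uniformly in $g$. Near a compact subset of an open face of $P$ it is given by a single inequality $f_i<0$.

By the implicit function theorem, each quadrilateral of Lemma 3.1 continues to a locally unique nondegenerate periodic trajectory of $\Omega$. These trajectories depend on $\epsilon$ but not on $h$ or $g$. We now define $2h$ to be the least of their lengths, so that $h\to h_0$. The chord joining $0$ to $a=(0,h)$ is then also a periodic trajectory of length $2h$.

**Lemma 3.2.** *For small $\epsilon$ and every admissible $g$, we have $\ell(\Omega)=2h$. The shortest trajectories are this chord and those continued quadrilaterals that have length $2h$.*

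*Proof.* Suppose that, along a sequence $\epsilon\to0$, there is a shortest trajectory $\gamma$ which is neither the chord nor a continued quadrilateral. It has at most four vertices and length at most $2h$. A subsequence converges to a polygon as in Lemma 3.1. Local uniqueness excludes a quadrilateral as the limit. Thus the horizontal diameter of $\gamma$ tends to $0$ and its vertical extent tends to $h_0$.

Let $p$ be a highest point of $\gamma$. Translate $\gamma$ so that $p$ lies on the $z$-axis and $\max_\gamma(z+|y|/10)=h$. Let $x^*$ attain this maximum, and put $r=|x^*-p|$. Both $|a-p|$ and $z(p)-z(x^*)$ lie in $[0,r/10]$.

Let $q\in\gamma$ have height at most $h/2$. The unit vector $e=(q-p)/|q-p|$ tends uniformly to $(0,-1)$, so $(x^*-p)\cdot e\le r/5$ for small $\epsilon$. Therefore
$$2h\ge r+|q-x^*|+|q-p|\ge2|q-p|+\tfrac45r,\qquad\text{and so}\qquad|q-a|\le h-\tfrac3{10}r.$$

The closed ball with centre $a$ and radius $h$ lies in $\{f_0<0\}\cup\{0\}$. If $0\in\gamma$, then $r=0$ and $p=a$. In that case the original trajectory is a translate of the chord lying in $\overline\Omega$, hence the chord itself, which was excluded.

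So $f_0<0$ on $\gamma$; at heights above $h/2$ this is clear. Also $f_4\le0$ on $\gamma$, because $g(y)\le|y|/10$. In a fixed neighbourhood of the chord, $\Omega$ coincides with $\{f_0<0,\ f_4<0\}$. Lowering $\gamma$ slightly therefore moves it into $\Omega$, contradicting tightness. $\Box$

### 3.3. Cancellation to all orders

Take $g$ with $g''(0)=\kappa\,\mathrm{Id}$, $\kappa>0$. Let $y$ and $y'$ be horizontal coordinates at the top and bottom of the chord. Then
$$L=2h+h^{-1}|y-y'|^2-\kappa|y|^2-2\epsilon|y'|^2+O(|(y,y')|^3).$$
For $2\epsilon<1/h$ the Hessian is nondegenerate of index $2$, and
$$|\det L''|^{1/2}=4\big(\kappa(h^{-1}-2\epsilon)+2\epsilon/h\big).\tag{3.1}$$
The $(y_1,y_1)$ entry of its inverse is a nonzero multiple of $h^{-1}-2\epsilon$.

All shortest trajectories are now nondegenerate. Fix $x_*=(0,h_0/2)$, and choose $U_2$ and $U_4$ containing no other critical points. By (2.4) and (2.6),
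$$I(\lambda;\chi)\sim e^{i\lambda\ell}\,\tau\sum_{k\ge0}(B_k-A_k)\,\tau^{-k}.\tag{3.2}$$
The numbers $A_k$ come from the chord and the $B_k$ from the quadrilaterals. All are real, $A_0$ and $B_0$ are positive, and the $B_k$ do not depend on $g$.

By (2.5) and Lemma 3.1, $B_0$ stays bounded as $\epsilon\to0$. By (2.5) and (3.1),
$$A_0=\frac{C}{\kappa(h^{-1}-2\epsilon)+2\epsilon/h},$$
where $C>0$ is independent of $\kappa$ and stays bounded away from zero. Thus we can fix a small $\epsilon$ and then find $\kappa>0$ with $A_0=B_0$. This value is realized by the admissible function
$$g_0(y)=\epsilon\big(\sqrt{|y|^2+\sigma^2}-\sigma\big),\qquad\sigma=\epsilon/\kappa.$$

For $k\ge1$ we isolate the highest derivative in $A_k$, as in [16]. The number $A_k$ involves at most $2(k-j)$ derivatives of $a_{2,j}\,dS$. By Proposition 2.1, these contain at most $2k+1$ derivatives of $g$. It also involves derivatives of $L$ up to order $2k+2$. Those of order $2k+2$ occur only through a nonzero multiple of
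$$\big\langle(L'')^{-1}\partial,\partial\big\rangle^{k+1}L,$$
with $L''$ frozen at the chord. The two labellings of the chord contribute with the same sign, by (2.5).

Adding $s\,y_1^{2k+2}$ to $g$ near $0$ changes $L$ by $-2s\,y_1^{2k+2}$ plus terms of higher order. It therefore leaves $A_0,\dots,A_{k-1}$ unchanged and changes $A_k$ by a nonzero real multiple of $s$. We can thus choose real numbers $s_1,s_2,\dots$ successively so that the formal perturbation $\sum_{k\ge1}s_ky_1^{2k+2}$ of $g_0$ gives $A_k=B_k$ for all $k$.

By Borel's construction this series is the Taylor series of a function $\psi$ supported in the unit disc. Since the series starts at order four, $\psi$ can be taken arbitrarily small in $C^2$. Then $g=g_0+\psi$ is admissible, and Lemma 3.2 applies to it.

For this $g$, formula (3.2) gives $I(\lambda;\chi)=O(\lambda^{-\infty})$, so $w$ is smooth near $\ell$. It is smooth on $(0,\ell)$ by Proposition 2.1. $\Box$

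## Appendix. Proof of Proposition 2.1

### A.1. Reduction to the boundary

For $f\in C_0^\infty(\mathbb R\times\partial\Omega)$, let $u$ solve the wave equation in $\Omega$ with boundary value $f$ and vanish in the distant past. Let $K(t-s,x,y)$ be the kernel of the map $f\mapsto\partial_\nu u$.

Let $\varphi_j$ be real orthonormal Dirichlet eigenfunctions and put $\psi_j=\partial_\nu\varphi_j$. Green's formula gives $(\partial_t^2+\lambda_j^2)\langle u,\varphi_j\rangle=-\langle f,\psi_j\rangle$. Hence, for $t>0$,
$$K(t,x,y)=-\sum_j\frac{\sin\lambda_jt}{\lambda_j}\,\psi_j(x)\psi_j(y).$$
Rellich's identity $\int_{\partial\Omega}\rho\,\psi_j^2\,dS=2\lambda_j^2$ then yields
$$I(\lambda;\chi)=\operatorname{tr}(\rho K_\lambda),\qquad K_\lambda=\int e^{i\lambda t}\chi(t)K(t)\,dt.\tag{A.1}$$
Boundary traces of this kind are used in [8].

### A.2. Localization

We use the following form of propagation of singularities; see [1], [11, Chapter XXIV] and [14]. In a strictly convex domain, the rays are the billiard trajectories and the geodesics of $\partial\Omega$. They depend continuously on their initial point in the closed unit coball bundle $B^*\partial\Omega$. The family $K_\lambda$ is compactly microlocalized, and its semiclassical wave front relation contains only pairs of points of $B^*\partial\Omega$ joined by a ray with length in $\operatorname{supp}\chi$.

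Only the diagonal of this relation contributes to (A.1), modulo $O(\lambda^{-\infty})$. Closed rays are tight, so by Lemma 2.1 none has length in $(0,\ell)$. Thus $w$ is smooth on that interval.

Let $Z_\delta\subset B^*\partial\Omega$ be the set of points lying on closed rays with length in $[\ell-\delta,\ell+\delta]$. These compact sets decrease to $Z_0$. A boundary geodesic is not a polygon, so by Lemma 2.1 the set $Z_0$ consists of the initial points of the shortest trajectories. In particular it lies in the open coball bundle.

Consequently the number of reflections is locally constant on $Z_0$. So $Z_0$ is a disjoint union of compact sets $Z^m$ homeomorphic to $\Sigma_m$. This proves the compactness of $\Sigma_m$.

Choose semiclassical pseudodifferential cutoffs $Q_m$, microlocally equal to the identity near $Z^m$ and supported in small disjoint neighbourhoods of these sets. For small $\delta$ their sum is the identity near $Z_\delta$, and so
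$$I(\lambda;\chi)=\sum_m\operatorname{tr}(\rho K_\lambda Q_m)+O(\lambda^{-\infty}).\tag{A.2}$$
Rays starting in the microsupport of $Q_m$ are uniformly transversal up to time $\ell+\delta$. Only their $m$-th impact can occur at a time in $\operatorname{supp}\chi$.

### A.3. Reflected waves

In the transversal region, the factorization of $\tau^2-\Delta$ provides semiclassical pseudodifferential operators $\mathcal N_\pm$ on $\partial\Omega$ with principal symbols $\pm\tau\cos\theta$. They send the trace of a wave to its normal derivative, with $\mathcal N_+$ for waves departing into $\Omega$ and $\mathcal N_-$ for waves arriving from $\Omega$.

Put $\mathcal N=\mathcal N_+-\mathcal N_-$. By the jump relation, $\mathcal N$ is the microlocal inverse of the near-diagonal part of the single layer operator. In particular it equals its transpose microlocally, and the departing wave with trace $f$ is the single layer potential with density $\mathcal Nf$.

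Away from the diagonal the single layer kernel has the expansion
$$G(x,y)\sim\frac{e^{-\tau r}}{2\tau}\Big(\frac{\tau}{2\pi r}\Big)^{(n-1)/2}\sum_{k\ge0}c_k(\tau r)^{-k},\qquad r=|x-y|,\quad c_0=1,\quad c_k\in\mathbb R.$$

The departing wave with trace $f$ arrives at its next impact with trace $G\mathcal Nf$. The boundary condition then creates a departing wave with the opposite trace. At the $m$-th impact, the normal derivative of the arriving and reflected waves together is therefore
$$\mathcal N(-G\mathcal N)^mf.\tag{A.3}$$

Insert (A.3) into (A.2), and let each $\mathcal N$ act on an adjacent kernel $G$. This gives the integral (2.4), with phase $L$ and leading amplitude (2.5).

The time cutoff multiplies the amplitude by $\chi(L)$ and adds terms containing derivatives of $\chi$ at $L$. Neither this cutoff nor $Q_m$ changes the amplitude near $\Sigma_m$. All critical points in the support are close to $\Sigma_m$, so non-stationary phase allows us to cut off the amplitude inside $U_m$.

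### A.4. The lower order terms

A formal solution $e^{-\tau\phi}\sum_k v_k\tau^{-k}$ of $(\tau^2-\Delta)u=0$ is determined by the real equations
$$|\nabla\phi|=1,\qquad2\nabla\phi\cdot\nabla v_k+v_k\Delta\phi=\Delta v_{k-1},\qquad v_{-1}=0.$$
Hence $\mathcal N_\pm$ preserve expansions with real phase and real coefficients in powers of $\tau$. The $a_{m,k}$ are therefore real near $\Sigma_m$.

Finally, flatten the boundary using its graph function. The second order coefficients of $\Delta$ then contain one derivative of that function, and the first order coefficients contain two. The symbol recursion for the factorization shows that the term of degree $1-k$ in $\mathcal N_\pm$ contains at most $k+1$ derivatives.

When a pseudodifferential operator acts on an oscillatory function, the correction of relative order $\tau^{-k}$ contains at most $k+1$ derivatives of the phase and $k$ derivatives of the amplitude. It follows that $a_{m,k}$ depends only on the $(k+1)$-jets of the boundary. $\Box$

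## References

[1] Andersson, K. G. and Melrose, R. B., The propagation of singularities along gliding rays, Invent. Math., **41** (1977), 197–232.

[2] Artstein-Avidan, S. and Ostrover, Y., Bounds for Minkowski billiard trajectories in convex bodies, Int. Math. Res. Not., 2014, 165–193.

[3] Balian, R. and Bloch, C., Distribution of eigenfrequencies for the wave equation in a finite domain III, Ann. Physics, **69** (1972), 76–160.

[4] Bezdek, D. and Bezdek, K., Shortest billiard trajectories, Geom. Dedicata, **141** (2009), 197–206.

[5] Bezdek, K. and Connelly, R., Covering curves by translates of a convex set, Amer. Math. Monthly, **96** (1989), 789–806.

[6] Ghomi, M., Shortest periodic billiard trajectories in convex bodies, Geom. Funct. Anal., **14** (2004), 295–302.

[7] Guillemin, V. and Melrose, R., The Poisson summation formula for manifolds with boundary, Adv. Math., **32** (1979), 204–232.

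[8] Hezari, H. and Zelditch, S., $C^\infty$ spectral rigidity of the ellipse, Anal. PDE, **5** (2012), 1105–1132.

[9] Hezari, H. and Zelditch, S., One can hear the shape of ellipses of small eccentricity, Ann. of Math., **196** (2022), 1083–1134.

[10] Hörmander, L., The analysis of linear partial differential operators I, Springer, Berlin, 1983.

[11] Hörmander, L., The analysis of linear partial differential operators III, Springer, Berlin, 1985.

[12] Koval, I. and Vig, A., Silent orbits and cancellations in the wave trace, arXiv preprint, 2024.

[13] Marvizi, S. and Melrose, R., Spectral invariants of convex planar regions, J. Differential Geom., **17** (1982), 475–502.

[14] Petkov, V. and Stoyanov, L., Geometry of the generalized geodesic flow and inverse spectral problems, second ed., Wiley, Chichester, 2017.

[15] Soga, H., Oscillatory integrals with degenerate stationary points and their application to the scattering theory, Comm. Partial Differential Equations, **6** (1981), 273–287.

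[16] Zelditch, S., Inverse spectral problem for analytic domains II: $\mathbb Z_2$-symmetric domains, Ann. of Math., **170** (2009), 205–269.
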